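# New lower bounds for the Bloch and Landau constants by gluing conical metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Bloch's constant exceeds 0.4582, and that Landau's constant and the locally univalent Bloch constant exceed 0.5251. The previous records, 0.4483 and 0.51, were computer-assisted. The numerical steps of our proof can be checked with a pocket calculator.

## 1. Introduction

For $f$ holomorphic in the unit disk $\mathbb D$, let $b(f)$ be the supremum of the radii of disks on which $f$ has an inverse branch. Bloch's constant $B$ is the infimum of $b(f)$ over all $f$ with $f'(0)=1$. The same infimum over locally univalent $f$ is $B_\infty$. Landau's constant $L$ is the infimum of the inradius of $f(\mathbb D)$ over all $f$ with $f'(0)=1$. Passing to the universal cover of $f(\mathbb D)$ shows that $L\ge B_\infty$.

**Known results.** Ahlfors [1] proved $B\ge\sqrt3/4=0.4330\ldots$ and $L\ge1/2$ in 1938. Work of Heins, Bonk [3], Chen–Gauthier [5] and Xiong raised the first bound by $3\cdot10^{-4}$. Work of Pommerenke, Yanagihara and Chen–Shiba [6] raised the second by $2\cdot 10^{-8}$. The best previous bounds are those of Wikström [11, 12] from 2026:
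$$B\ge \sqrt3/4+0.0153=0.4483\ldots,\qquad L\ge B_\infty>0.51 .$$
From above, Ahlfors and Grunsky [2] proved $B\le0.47186\ldots$, and Zhang [13] recently showed that this inequality is strict. Rademacher [10] proved $L\le 0.54325\ldots$ and conjectured equality.

**Theorem 1.**
$$B\ge \frac{\sqrt3}{4}\cdot1.062\,e^{-0.0036}>0.4582,\qquad L\ge B_\infty\ge \frac12e^{1/19-0.0036}>0.5251 .$$

This removes more than 40% of each remaining gap. We do not determine the exact values.

**Method.** Kraus, Roth and Sugawa [7] bound hyperbolic metrics from below by gluing in explicit radial metrics with a conical singularity or a cusp. Their gluing lemma applies when the seam carries curvature of the favorable sign. We glue the same radial metrics along the Voronoi graph of the singular points. If the sign is required to be favorable everywhere, this is Ahlfors' construction and gives his bounds.

The new step is to glue beyond that range. We show that the favorable parts of the seams compensate for the others, in a mean weighted by a Green's function. This reduces to an inequality for the three angles of a Euclidean triangle. (Triangles spanned by singular points also underlie the solution of the spherical Bloch problem by Bonk and Eremenko [4].)

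We use two classical results.

* **Bonk's distortion theorem** [3]. If $g$ is holomorphic in $\mathbb D$, $g(0)=1$ and $(1-|\zeta|^2)|g(\zeta)|\le1$, then $\operatorname{Re}g(\zeta)\ge(1-\sqrt3s)/(1-s/\sqrt3)^3$ for $s=|\zeta|\le1/\sqrt3$.
* **Pick's inequality** [9]. If $a_1\zeta+a_2\zeta^2+\cdots$ maps $\mathbb D$ injectively into $\mathbb D$, then $|a_2|\le2|a_1|(1-|a_1|)$.

## 2. The glued metric

We treat two cases together. Put $\delta=0.0036$ and fix the following data.

| | $\mu(t)$ | $c$ | $R$ | $Q=1+\varepsilon$ | $K$ |
|---|---|---|---|---|---|
| Case I | $\dfrac{\sqrt3}{\sqrt t\,(3-t)}$ | $3/4$ | $1.062$ | $1.128$ | $3$ |
| Case II | $\dfrac1{t(1-\log t)}$ | $1$ | $e^{1/19}$ | $10/9$ | $10/3$ |

The metrics $\mu(|z|)|dz|$ are $\lambda_{1/2,3}$ and $\lambda_{1,e}$ in the notation of [7]. They have curvature $-1$, and $\mu\ge\mu(1)=\sqrt c$.

Let $X$ be a closed oriented flat surface with cone points. Let $V=V_0\sqcup V_1$ be a nonempty finite set containing all the cone points. Assume that $Y=X\setminus V_0$ is hyperbolic, and that each point of $V_1$ has angle $2\pi n$ with an integer $n\ge2$. In Case II assume $V_1=\emptyset$.

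Let $t(z)$ be the flat distance from $z$ to $V$. Let $\lambda$ be the density, relative to the flat metric, of the complete metric of curvature $-1$ on $Y$. Since $\lambda\to\infty$ at $V$, it attains a minimum $\lambda_0$.

**Theorem 2.** $\lambda_0\max t>\sqrt c\,Re^{-\delta}$.

*Proof of Theorem 1 from Theorem 2.* Let $f'(0)=1$, $0<r<1$ and $\eta>0$. Give $\mathbb D$ the flat cone metric $|f'||d\zeta|$. Choose a Jordan domain $P$ with $r\mathbb D\subset P\Subset\mathbb D$, bounded by a geodesic polygon that avoids the critical points. Let $X$ be the double of $P$.

Let $V_1$ consist of the critical points in both copies of $P$. Let $V_0$ be a finite $\eta$-dense subset of $\partial P$ that contains the corners and has at least three points. For $z\in P$, there is an inverse branch of $f$ on the disk about $f(z)$ of radius $\operatorname{dist}(z,V_1\cup\partial P)$. Hence $\max t\le b(f)+\eta$. Since $r\mathbb D\subset Y$, we have $\lambda_0\le\lambda(0)\le2/r$.

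Letting $r\to1$ and $\eta\to0$ gives $b(f)\ge\frac12\sqrt c\,Re^{-\delta}$. Case I always applies, and Case II applies when $f$ is locally univalent. ∎

To prove Theorem 2, rescale so that $\max t=R$, and **suppose for a contradiction that $\lambda_0\le\sqrt c\,e^{-\delta}$.** Gradients, Laplacians and the area element $dA$ are flat unless marked otherwise.

We use the standard Voronoi decomposition of $(X,V)$; see [8, §4]. The points with at least two shortest paths to $V$ form a finite graph with the following properties.

* Each edge develops onto a segment of the perpendicular bisector of two points at distance $2a>0$. Parametrize it by the polar angle $\varphi\in(-\pi/2,\pi/2)$ at one of these points, so that $t=a/\cos\varphi$. Its length element is $t\,d\varphi/\cos\varphi$.
* The shortest paths from an edge to $V$ sweep out two triangles, each with area element $t\,dt\,d\varphi$. These triangles tile $X$.
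* At a vertex there are $n\ge3$ shortest paths, with consecutive angles $2\theta_1,\dots,2\theta_n$, where $\sum\theta_i=\pi$. The $i$-th edge bisects the $i$-th angle, and $t$ has initial derivative $-\cos\theta_i$ along it.

Computing the jump of the normal derivative across the edges gives
$$\Delta\log\mu(t)=\mu(t)^2dA+\sigma\quad\text{on }X\setminus V.$$
Here $\sigma$ is the signed measure on the edges given by
$$d\sigma=-\frac{2t\mu'(t)}{\mu(t)}\,d\varphi=c\,(1-\tilde q(t))\,d\varphi,$$
where $\tilde q=(3t-1)/(3-t)$ in Case I and $\tilde q=(1+\log t)/(1-\log t)$ in Case II. It is negative where $t>1$. In both cases $\tilde q(t)/t^2$ is increasing and $\tilde q(R)\le Q$. Therefore
$$d\sigma\ge c\,(1-q)\,d\varphi,\qquad q:=Qt^2/R^2\le Q. \tag{1}$$

Write $\mu$ for $\mu(t(z))$, and put
$$h=\log(\lambda/\mu),\qquad S=2\lambda^2h-\lambda^2+\mu^2\ge0 .$$
Near a point of $V_1$ of angle $2\pi n$, in a holomorphic coordinate $\zeta$, we have $h=-(n/2-1)\log|\zeta|+O(1)$. The point mass of $\Delta h$ there is thus nonpositive. Consequently
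$$-\Delta h+2\lambda^2h\,dA\ \ge\ S\,dA+\sigma\quad\text{on }Y. \tag{2}$$
Near $V_0$ we have $\lambda\sim1/(t\log(1/t))$. It follows that $h$ is bounded below on $Y$.

## 3. A test function

**Lemma 3.** There is a bounded, positive, locally Lipschitz function $\Psi$ on $Y$ such that
$$t\,|\nabla\log\Psi|\le\max(K,\ 2.27\,t\lambda) \tag{3}$$
and
$$\int_Y\Psi\,(S\,dA+d\sigma)<0. \tag{4}$$

*Proof.* Take a universal covering $\mathbb D\to Y$ sending $0$ to a minimum point of $\lambda$. The flat metric lifts to $|g||d\zeta|$ with $g$ holomorphic, and $\lambda=2/((1-|\zeta|^2)|g|)$. Write $s=|\zeta|=\tanh(\rho/2)$. Bonk's theorem applied to $g/g(0)$ gives
$$\frac{\lambda}{\lambda_0}\le\Lambda(s):=\frac{(1-s/\sqrt3)^3}{(1-s^2)(1-\sqrt3s)},\qquad s<1/\sqrt3 .$$
The function $\Lambda$ is increasing. Since $\log|g|$ is subharmonic and $\mu\ge\sqrt c$, we also have
$$\operatorname*{mean}_{|\zeta|=s}h\le-\delta-\log(1-s^2)\le\rho^2/4-\delta. \tag{5}$$

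The function
$$G(\rho)=\cosh\rho\,\log\coth\frac\rho2-1=\sum_{n\ge1}\frac{4n}{4n^2-1}e^{-2n\rho}$$
satisfies $\Delta_{\rm hyp}G=2G$ for $\rho>0$. The series shows that it is log-convex, so $\kappa=-G'/G$ is decreasing. Direct evaluation gives the following upper bounds.

| $s$ | .13 | .137 | .16 | .21 | .27 | .31 | .327 |
|---|---|---|---|---|---|---|---|
| $\kappa\le$ | 3.037 | 2.974 | 2.803 | 2.555 | 2.377 | 2.296 | 2.268 |
| $\Lambda\le$ | 1.039 | 1.0436 | 1.062 | 1.116 | 1.219 | 1.323 | 1.379 |

Let $\rho_0=0.26147\ldots$ correspond to $s=0.13$, and put $\kappa_0=\kappa(\rho_0)=3.0364\ldots$. Define the radial function
$$\psi=G(\rho_0)e^{-\kappa_0(\rho-\rho_0)}\quad(\rho\le\rho_0),\qquad \psi=G(\rho)\quad(\rho\ge\rho_0).$$
Each entry for $\kappa$, multiplied by the entry for $\Lambda$ in the next column, is less than $3.17$. Hence
$$|\nabla\log\psi|\le\max(3.17\lambda_0,\ 2.27\lambda).$$
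Since $3.17\sqrt c\,e^{-\delta}R<K$, the function $\psi$ satisfies (3).

Let $\Psi$ be the sum of $\psi$ over the fibers of the covering. The sum converges and is bounded, because $\psi=O(e^{-2\rho})$ and the orbit of $0$ is uniformly separated. It inherits (3).

The function $\psi$ is $C^1$ across $\rho=\rho_0$. So $k=(2-\Delta_{\rm hyp})\psi$ is an integrable function, which vanishes for $\rho>\rho_0$. On $(0,\rho_0)$, the product $k\sinh\rho$ is a positive multiple of
$$\big(\kappa_0\cosh\rho-(\kappa_0^2-2)\sinh\rho\big)e^{-\kappa_0\rho}>0 .$$
Elementary integration shows that the mean of $\rho^2$ for this density on $(0,\rho_0)$ is $0.0142\ldots$, which is less than $4\delta=0.0144$. By (5), $\int kh\,dA_{\rm hyp}<0$.

Now test the lift of (2) against $\psi$, cut off smoothly on $n\le\rho\le n+1$. By (5) and the lower bound for $h$, the circular means of $|h|$ are $O(1+\rho^2)$. The error from the cutoff is therefore $O(n^2e^{-n})$. Since $S\ge0$ and $\int\Psi\,d|\sigma|<\infty$, we may let $n\to\infty$. This gives
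$$\int_Y\Psi\,(S\,dA+d\sigma)\le\int_{\mathbb D}kh\,dA_{\rm hyp}<0.\qquad∎$$

## 4. Proof of Theorem 2

We show that (3) forces the integral in (4) to be nonnegative. For $\gamma>0$, let $\Phi_\gamma$ solve
$$\Phi'(\varphi)+\frac{K|\Phi(\varphi)|}{\cos\varphi}=1-\frac{\gamma}{\cos^2\varphi},\qquad\Phi(0)=0,\qquad|\varphi|<\frac\pi2. \tag{6}$$
For $q>0$ and $0<\theta<\pi$, define
$$F(q,\theta)=\Phi_{q\sin^2\theta}\Big(\frac\pi2-\theta\Big),\qquad \bar u(q)=\frac1{K-1}-\frac q{K+1}.$$
Since $\Phi_\gamma$ is odd, $F(q,\pi-\theta)=-F(q,\theta)$.

**Proposition 4.** Let $0<q\le Q$.

(a) $|F(q,\theta)|\le\bar u(q)\sin\theta$.

(b) If $n\ge3$, $\theta_i>0$ and $\theta_1+\dots+\theta_n=\pi$, then $\sum_iF(q,\theta_i)\ge0$.

This is proved in Section 5. The next lemma shows that the term $S$ pays for the points where the maximum in (3) exceeds $K$. Put $w=t\lambda$ and $m=t\mu$.

**Lemma 5.** Let $z\in X\setminus V$. Along any shortest path from $V$ to $z$,
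$$2\int_0^{t(z)}\Psi S\,t\,dt\ \ge\ c\,\bar u(q)\,(2.27w-K)_+\Psi,$$
where the right side is evaluated at $z$, with $q$ as in (1).

*Proof.* About any point of $X\setminus V$ there is an immersed flat disk of radius $t$. Its lift to $\mathbb D$ is injective, since a primitive of $g$ inverts it up to a Euclidean motion. After normalization its first coefficient has modulus $w/2$. Schwarz's lemma and Pick's inequality give
$$w\le2,\qquad t|\nabla\log\lambda|\le4-2w .$$
So along the path $tw'\le w(5-2w)$, and $t\Psi'\le4.54\Psi$ by (3). Direct calculation gives $m'\ge t\mu^2\ge ct$.

Put $y=(w-m)_+$ and $\tau=y/w$. Almost everywhere on the path,
$$t(\Psi y^3)'\le\Psi y^2\,(4.54y+15w-6w^2)\le\Psi y^2\,\frac{(15+4.54\tau)^2}{24}.$$
Where $y>0$, Taylor's formula and the concavity of the logarithm give
$$t^2S=\int_m^w(w-v)\Big(4+4\log\frac vm\Big)dv\ge y^2\Big(2+\frac23\log\frac wm\Big)\ge y^2\Big(2+\frac{2\tau}3+\frac{\tau^2}3\Big).$$
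The last bracket exceeds $(15+4.54\tau)^2/128$, because the difference is a quadratic with positive constant term and negative discriminant. Thus $\Psi St\ge\frac3{16}(\Psi y^3)'$. Since $y\to0$ at $V$,
$$2\int_0^{t(z)}\Psi S\,t\,dt\ge\tfrac38\Psi y^3. \tag{7}$$

Consider $m+\sqrt{0.9\,c\,\bar u(q)}$ as a function of $t\in(0,R]$. The square root is at least $0.38$, so its derivative has modulus less than $ct$. The sum is therefore increasing. At $t=R$ it is less than $1.31$ in Case I and less than $1.45$ in Case II. In both cases this is below $K/2.27$.

Hence $D:=K/2.27-m\ge\sqrt{0.9\,c\,\bar u(q)}$. Using $y^3\ge\frac{27}4D^2(y-D)_+$ and $\frac{81}{32}\cdot0.9>2.27$, we obtain
$$\tfrac38y^3\ge2.27\,c\,\bar u(q)(y-D)_+=c\,\bar u(q)(2.27w-K)_+ .$$
Together with (7), this proves the lemma. ∎

On a Voronoi edge we have $q=\gamma/\cos^2\varphi$ with $\gamma$ constant, so $\Phi_\gamma(\varphi)=F(q,\pi/2-\varphi)$. By (3),
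$$|d\Psi/d\varphi|\le\Psi\max(K,2.27w)/\cos\varphi.$$
Equation (6) and Proposition 4(a) now give
$$\frac d{d\varphi}(\Psi\Phi_\gamma)\le\Psi\big[\,1-q+\bar u(q)(2.27w-K)_+\big].$$

Multiply by $c$ and integrate over the edge. By (1), the term $1-q$ contributes at most the integral of $\Psi\,d\sigma$ over the edge. By Lemma 5, the other term contributes at most the integral of $\Psi S\,dA$ over the two adjacent triangles. On the left, an endpoint $v$ at which the edge has half-angle $\theta_i$ contributes $c\Psi(v)F(q(v),\theta_i)$. At the lower endpoint this uses the oddness of $\Phi_\gamma$.

Summing over the edges and using Proposition 4(b), we get
$$\int_Y\Psi\,(S\,dA+d\sigma)\ \ge\ c\sum_v\Psi(v)\sum_iF(q(v),\theta_i)\ \ge\ 0 .$$
This contradicts (4) and proves Theorem 2. ∎

## 5. Proof of Proposition 4

### 5.1. Basic properties

Let $0<\theta\le\pi/2$ and $x=\cos\theta$, and write $F(q,\theta)=u(q,x)\sin\theta$. The function $F$ is locally Lipschitz. Comparison for (6) shows that it is decreasing in $q$. It is also concave in $q$, because a convex combination of solutions of (6) is a subsolution. Equation (6) says that almost everywhere
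$$-F_\theta+2q\cot\theta\,F_q+K|u|=1-q. \tag{8}$$

Let $u_\pm$ be the functions obtained in the same way when $|\Phi|$ is replaced by $\pm\Phi$ in (6). Solving these linear equations gives
$$u_\pm(q,x)=\int_0^{\xi}\Big(\frac1C-qC\Big)e^{\mp Kr}dr,\qquad \xi=\operatorname{artanh}x,\quad C=\cosh r-x\sinh r. \tag{9}$$
The right side of (6) is decreasing for $\varphi\ge0$, so a solution that becomes negative stays negative. Therefore:

* $u=u_+$ whenever either of them is nonnegative;
* $u=u_-<0$ if $q(1-x^2)\ge1$ and $x>0$;
* $u\ge0$ if $q\le1$.

In (9), $C$ decreases in $x$ and in $r\in[0,\xi]$. If $u_+\ge0$ and $x>0$, the integrand is thus nonnegative at $r=\xi$. This yields:

**(M)** Once $u(q,x)\ge0$ at some $x>0$, the function $u(q,\cdot)$ increases from there on. Its limit as $x\to1$ is $\bar u(q)$.

Put $j_\pm=-\partial_qu_\pm$. The linear versions of (8) give, at $q=Q$,
$$(1-x^2)j_\pm'+(\pm K+x)j_\pm=1,\qquad(1-x^2)u_\pm'+(\pm K-x)u_\pm=-\varepsilon+2Qxj_\pm, \tag{10}$$
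with $j_\pm=u_\pm=0$ at $x=0$.

We use the following further constants.

| | $\alpha$ | $\beta$ | $M$ | $x_0=\sqrt{\varepsilon/Q}$ | $x_1$ | $\nu=(K-3)/2$ |
|---|---|---|---|---|---|---|
| I | .4 | .228 | .03 | .3368… | .45 | 0 |
| II | .335 | .19 | .026 | .3162… | .43 | 1/6 |

Put
$$H(\theta)=F(Q,\theta),\qquad N(\theta)=\sin\theta\,(\alpha\cos\theta-\beta).$$
Write $\theta^\circ$ for the number of degrees in $\theta$. The function $N$ is concave and nonnegative on $[0,55^\circ]$, and it satisfies
$$N\le2M\ \text{ on }[0,55^\circ],\qquad N\ge M\ \text{ on }[11^\circ,47^\circ],\qquad N(\theta)\le0.0019\,(68-\theta^\circ)\ \text{ on }[0,54^\circ]. \tag{11}$$
For the first bound, evaluate $N$ at its maximum, where $2\alpha x^2-\beta x=\alpha$. For the second, evaluate at the endpoints. For the third, use the tangent at $40^\circ$.

### 5.2. Lower bounds in the positive range

By (10), $J=(1+x)^{1+\nu}j_+$ satisfies
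$$(1-x)J'+(2+\nu)J=(1+x)^\nu\ge1+\nu(x-x^2/2).$$
Comparison gives $J\ge x-x^2/2$. Then $U=(1+x)^{2+\nu}u_+(Q,x)$ satisfies
$$(1-x)U'+(1+\nu)U=-\varepsilon(1+x)^{1+\nu}+2QxJ\ge-\varepsilon(1+x)(1+\nu x)+Q(2x^2-x^3).$$
The solution $\sum_{n\ge1} p_nx^n$ of the corresponding equality has
$$p_1=-\varepsilon,\quad p_2=-\frac\varepsilon2,\quad p_3=\frac{4Q-\varepsilon(1+\nu)}6,\quad p_4=\frac{(2-\nu)p_3-Q}4,$$
and $p_{n+1}=\frac{n-1-\nu}{n+1}p_n$ for $n\ge4$. All $p_n$ with $n\ge3$ are positive. Hence
$$u_+(Q,x)\ge\ell(x):=(1+x)^{-2-\nu}\sum_{n=1}^{12}p_nx^n. \tag{12}$$

The function $\ell$ is convex on $[0,1]$. Indeed, differentiating twice shows that $-(x+x^2/2)(1+x)^{-2-\nu}$ and $x^n(1+x)^{-2-\nu}$ for $n\ge3$ are all convex there. Evaluation gives $\ell(x_1)>0$ and the following rounded values.

| Case | $x$ | $\ell(x)$ | $\ell'(x)$ |
|---|---|---|---|
| I | .55 | .01810 | .2105 |
| I | .80 | .09332 | .4022 |
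| II | .55 | .01888 | .1820 |
| II | .85 | .09625 | .3391 |

The tangents at these points show that $\ell(x)\ge\alpha x-\beta$ for $x\ge0.57$, and that $\ell(x)\ge0.18(x-0.465)$ for $x\ge0.465$. Consequently
$$H\ge0\ \text{ if }x\ge x_1,\qquad H\ge N\ \text{ on }(0,55^\circ],\qquad H(\theta)\ge0.0019\,(62-\theta^\circ)\ \text{ on }[47^\circ,62^\circ]. \tag{13}$$
For the last bound, $0.18\sin\theta(\cos\theta-0.465)$ is concave on the interval, so it suffices to check the endpoints.

### 5.3. A lower bound in the negative range

We claim that
$$u(Q,x)\ge-x(\alpha-\beta-2\alpha x^2)\qquad(0\le x\le x_1). \tag{14}$$
The bracket is positive on this interval, so we may assume $u(Q,x)<0$.

*The range $x\le x_0$.* Here $u=u_-$. By (10), the Taylor coefficients of $j_-$ and $u_-$ satisfy $j_0=u_0=0$, $j_1=1$, $u_1=-\varepsilon$ and
$$(n+1)j_{n+1}=Kj_n+(n-2)j_{n-1},\qquad(n+1)u_{n+1}=Ku_n+nu_{n-1}+2Qj_{n-1}.$$
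All $j_n$ are nonnegative and $u_3,u_4>0$, so $u_n>0$ for all $n\ge3$. Keeping the terms up to $u_6$, we find that $u_-/x+\alpha-\beta-2\alpha x^2$ is at least
$$.044-.192x-.326x^2+1.058x^3+1.69x^4+2.29x^5\quad\text{(Case I)},$$
$$.0338-.1852x-.21x^2+1.17x^3+1.97x^4+2.79x^5\quad\text{(Case II)}.$$
Divide with remainder by $z^2$, where $z=x-.25$ in Case I and $z=x-.22$ in Case II. The quotients have positive coefficients and constant term greater than $.6$. Each polynomial is then at least $.0009-.01|z|+.6z^2>0$ for $x\ge0$.

*The range $x_0\le x\le x_1$.* Let $q_1=1/(1-x^2)\ge Q$, and let $q_*<Q$ be the zero of the affine function $u_+(\cdot,x)$. Then $u(q_*,x)=0$ and $u(q_1,x)=u_-(q_1,x)$. Concavity in $q$ gives
$$u(Q,x)\ge T\,u_+(Q,x),\qquad T=\frac{u_-(q_1,x)}{u_+(q_1,x)} .$$
For $q=q_1$, the bracket in (9) is a constant multiple of $\sinh(\xi-r)\tanh(\xi-r)$. We have $\xi\le.485$ and $K\xi\le1.54$. Moreover $.96v^2\le\sinh v\tanh v\le v^2$ for $0\le v\le.485$. Hence
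$$T\le\frac{\int_0^1(1-v)^2e^{1.54v}dv}{.96\int_0^1(1-v)^2e^{-1.54v}dv}<2.267<1.27\,(1+x_0)^{2+\nu}.$$
Since $u_+(Q,x)<0$, (12) now gives $u(Q,x)\ge1.27\sum_{n=1}^4p_nx^n$. So $u/x+\alpha-\beta-2\alpha x^2$ is at least
$$.0094-.0813x+.1279x^2+.1058x^3\quad\text{(Case I)},\qquad .0038-.0706x+.243x^2\quad\text{(Case II)}.$$
Each is positive at $x_0$ and increasing for $x\ge x_0$. This proves (14).

By (13), (14) and (11),
$$H(\theta)<0\quad\Longrightarrow\quad\theta>63^\circ\ \text{ and }\ -H(\theta)\le\tfrac12N(\pi-2\theta)\le M. \tag{15}$$

Part (a) of the proposition follows. Where $u\ge0$, use (M). Where $u<0$, monotonicity in $q$ and (14) give $|u|\le(\alpha-\beta)x_1<.08<\bar u(q)$. Oddness covers $\theta>\pi/2$.

### 5.4. Proof of part (b)

By oddness, the case $n=3$ says that $F(q,\cdot)$ is subadditive on $(0,\pi)$, and this implies the general case. By continuity it suffices to treat acute and obtuse triangles.

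*Acute triangles.* Since $F$ decreases in $q$, we may take $q=Q$. Let $\theta_1\le\theta_2\le\theta_3$. Then $H(\theta_1)\ge0$ by (15).

Suppose $H(\theta_2)<0$. Then $H(\theta_3)<0$ by (M). The angle $\theta_1$ is the mean of $\pi-2\theta_2$ and $\pi-2\theta_3$, both of which are below $54^\circ$. By (13), concavity of $N$, and (15),
$$H(\theta_1)\ge N(\theta_1)\ge\tfrac12N(\pi-2\theta_2)+\tfrac12N(\pi-2\theta_3)\ge-H(\theta_2)-H(\theta_3).$$

Suppose instead that only $H(\theta_3)$ is negative. Then $\cos\theta_2>x_0$, so $\theta_2<72^\circ$ and $\theta_1>18^\circ$. If $\theta_1\le47^\circ$, then $H(\theta_1)\ge M\ge-H(\theta_3)$.

If $\theta_1>47^\circ$, the last inequality of (13) holds for both $\theta_1$ and $\theta_2$; above $62^\circ$ it follows from $H\ge0$. By (11) and (15),
$$H(\theta_1)+H(\theta_2)\ge0.0019\,(\theta_3^\circ-56)\ge\tfrac12N(\pi-2\theta_3)\ge-H(\theta_3).$$

*Obtuse triangles.* Fix $q\le Q$ and omit it from the notation. We must show that
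$$F(\theta)\le F(\theta_1)+F(\theta_2)\qquad\text{when }\theta_1\le\theta_2,\quad\theta=\theta_1+\theta_2<\pi/2 .$$
If $F(\theta)\ge0$, this follows from (M) and $\sin\theta\le\sin\theta_1+\sin\theta_2$. So let $F(\theta)<0$, which forces $q>1$.

We have $F(\theta_1)\ge N(\theta_1)\ge0$ and $F(\theta_2)\ge-M$. The claim is therefore clear if $F(\theta_2)\ge0$ or if $\theta_1\ge11^\circ$.

In the remaining case, $\theta_1<11^\circ$, and $F<0$ on $[\theta_2,\theta]$ by (M). Where $F<0$, concavity in $q$ and nonnegativity at $q=1$ give $F_q\le F/(q-1)$. Also $|u|\le(\alpha-\beta)x$ there, by (14). So (8) yields, almost everywhere in that region,
$$F_\theta\le q-1+|u|\Big(K-\frac{2qx}{q-1}\Big)\le\varepsilon+(\alpha-\beta)\,x\Big(K-\frac{2Qx}\varepsilon\Big)_+\le\varepsilon+\frac{(\alpha-\beta)K^2\varepsilon}{8Q}.$$
By continuity, the integrated form of this bound holds for every $q$.

The last constant is below $.151$ in Case I and below $.132$ in Case II. On the other hand, with angles in radians, concavity gives
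$$\frac{N(\theta_1)}{\theta_1}\ge \frac{N(11\pi/180)}{11\pi/180},$$
which exceeds $.163$ in Case I and $.137$ in Case II. Hence
$$F(\theta)-F(\theta_2)\le N(\theta_1)\le F(\theta_1).$$
This proves Proposition 4 and completes the proof of Theorem 1. ∎
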